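\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\del}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ttimes}{\mathbin{\widetilde{\times}}}

\title[PSC and non-orientable connected sums]{Positive scalar curvature and non-orientable connected sums with elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

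\begin{abstract}
We show that Kreck's exotic manifold $\RP^4\#K3$ admits a metric of positive scalar curvature.
More generally, let $X$ be a closed $4$-manifold of positive scalar curvature whose fundamental group contains an orientation-reversing element of order two.
We prove that $X\#M$ admits such a metric for every simply connected elliptic surface $M$, and for infinitely many surfaces $M$ of general type.
No stabilization is needed.
The proof uses an involution on $M$ and an equivariant handle decomposition without $3$-handles.
It also identifies the smooth type of $\RP^4\#K3$: this manifold is a circle sum of seven copies of $\RP^4$, summed with eight copies of $S^2\times S^2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Non-orientable $4$-manifolds and positive scalar curvature}

The $K3$ surface has no metric of positive scalar curvature (PSC), by the theorem of Lichnerowicz.
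Seiberg--Witten theory extends this conclusion to all K\"ahler surfaces with $b^+>1$ \cite{Wi94}, and the obstruction survives connected sum with any oriented rational homology $4$-sphere.
Both arguments depend on an orientation.
In this paper we ask what remains of them after a connected sum with a non-orientable manifold.

Such sums are among the oldest exotic $4$-manifolds.
Kreck \cite{Kr84} showed that $\RP^4\#K3$ is homeomorphic, but not diffeomorphic, to $\RP^4\#11(S^2\times S^2)$.
The same holds with $\RP^4$ replaced by the non-orientable $S^3$-bundle $S^1\ttimes S^3$.
Ruberman and Saveliev \cite{RS07} used Dirac operators on manifolds with periodic ends to prove that $(S^1\ttimes S^3)\#K3$ and related exotic manifolds have no PSC metric.
Li and Zhang \cite{LZ25} found further obstructions on non-orientable manifolds using minimal hypersurfaces.
These methods require an infinite fundamental group.

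They therefore say nothing about the two classical sources of exotic manifolds with fundamental group $\Z/2$: Kreck's manifold, and the fake projective spaces of Cappell--Shaneson \cite{CS76} and Fintushel--Stern \cite{FS81}.
To our knowledge, the existence of a PSC metric has remained undecided in both cases.
The universal cover of Kreck's manifold gives no obstruction, since it is $K3\#\overline{K3}\cong 22(S^2\times S^2)$ \cite{Go88}.
In dimensions at least five, the corresponding existence question is handled by bordism methods; see Botvinnik--Rosenberg \cite{BR21}.
In dimension four, bordism gives only a stable statement: the classification in \cite{HKT94} yields a PSC metric on $\RP^4\#K3\#k(S^2\times S^2)$ for some unspecified $k$.
This does not decide the case $k=0$.
For instance, $K3\#\overline{\CP}{}^2$ also acquires a PSC metric after stabilization, but has none itself.

\subsection{Main theorem}

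We settle the question for Kreck's manifold, as a special case of a general existence theorem.
For $g,n\geq 1$, let $M(g,n)$ be the double cover of $\CP^1\times\CP^1$ branched along a smooth curve of bidegree $(2g+2,2n)$.
It is simply connected, and it is minimal of general type when $g\geq 2$ and $n\geq 3$.

\begin{theo}\label{main}
Let $X$ be a closed connected $4$-manifold which admits a PSC metric.
Suppose that $\pi_1(X)$ contains an orientation-reversing element of order two.
Let each of $M_1,\dots,M_r$ be a simply connected elliptic surface or one of the surfaces $M(g,n)$.
Then
\[
X\#M_1\#\cdots\#M_r
\]
admits a PSC metric.
In particular, $\RP^4\#K3$ admits a PSC metric.
\end{theo}

For spin elliptic surfaces and $X=\RP^4$, the proof also describes the diffeomorphism type.
A \emph{circle sum} of two $4$-manifolds is formed by removing a tubular neighborhood of an orientation-reversing circle from each and gluing the boundaries; see Subsection~\ref{circle sums}.
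We write $E(n)_{p,q}$ for the simply connected elliptic surface with Euler characteristic $12n$ and multiple fibers of coprime multiplicities $p,q$, so that $K3=E(2)_{1,1}$.

\begin{theo}\label{diffeo}
For every even $n\geq 2$, there is an iterated circle sum $R_n$ of seven copies of $\RP^4$ such that
\[
\RP^4\#E(n)_{p,q}\cong R_n\#(6n-4)(S^2\times S^2)
\]
for all coprime odd $p,q$.
In particular, $\RP^4\#K3\cong R_2\#8(S^2\times S^2)$.
\end{theo}

\begin{rem}
We do not decide whether the fake projective spaces of \cite{CS76,FS81} admit PSC metrics.
We also do not know whether ``order two'' can be replaced by ``finite order'' in Theorem~\ref{main}.
\end{rem}

\subsection{Comparison with known obstructions}

The example of Ruberman--Saveliev shows that non-orientability of $X$ is not enough in Theorem~\ref{main}.
Their argument, in the form recalled in Section~\ref{obstruction}, combines with Theorem~\ref{main} to give a complete answer for a large class of fundamental groups.

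\begin{cor}\label{dichotomy}
Let $X$ be a closed connected $4$-manifold with $w_2(X)=0$ which admits a PSC metric.
Suppose that $\pi_1(X)$ is a free product of cyclic groups and has no element of order four.
Then $X\#K3$ admits a PSC metric if and only if $\pi_1(X)$ contains an orientation-reversing element of order two.
\end{cor}

\subsection{Outline of the proof of the main theorem}

It is classical that the double of a $4$-dimensional handlebody with handles of index at most two is built from $S^4$ by surgeries of codimension at least three, and so has a PSC metric.
We use a twisted form of this fact.
Let $\iota$ be an orientation-preserving involution of a compact $4$-manifold $W$ which is free on $\del W$.
Identifying $x$ with $\iota x$ for $x\in\del W$ gives a closed non-orientable manifold $Q(W)$.
If $W$ is the complement of a ball around an isolated fixed point of an involution on $M$, then $Q(W)=\RP^4\#M$.
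By the equivariant surgery theorem, attaching equivariant $2$-handles to $W$ preserves the existence of a PSC metric on $Q(W)$.

The task is thus to find an involution on $M$ for which the punctured manifold needs no equivariant $3$-handles.
We take an involution of a Lefschetz fibration which rotates the base.
Its $3$-handles contain fixed points and cannot be cancelled.
However, each of them merges with a pair of Lefschetz handles into one invariant $2$-handle.

For general $X$ there is no $\RP^4$ summand to work with.
We first show that a sum of $M$ with a non-orientable manifold splits off an $S^2$-bundle over $S^2$.
The element of order two converts this summand into a circle summand $\RP^4$ or $\RP^2\times S^2$, and the argument above then applies to what is left of $M$.

\subsection{Examples}

Theorem~\ref{main} applies to $X=\RP^4$ and to $X=\RP^2\times\Sigma$ for every closed surface $\Sigma$.
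Theorem~\ref{diffeo} shows that the infinitely many homotopy $K3$ surfaces $E(2)_{p,q}$ become diffeomorphic after a single sum with $\RP^4$.
We return to these examples in Section~\ref{examples}.

\subsection{Outline of this paper}

Section~\ref{prelim} collects the facts we use about surgery, circle sums and complex surfaces.
In Section~\ref{folding} we study the manifolds $Q(W)$.
In Section~\ref{handles} we construct the involutions and their handle decompositions, and in Section~\ref{logs} we treat multiple fibers.
Theorems~\ref{main} and~\ref{diffeo} are proved in Section~\ref{proofs}, and Corollary~\ref{dichotomy} in Section~\ref{obstruction}.
Section~\ref{examples} contains the examples.

\section{Preliminaries}\label{prelim}

\subsection{Notations}

All manifolds are smooth, corners are rounded without comment, and $\cong$ denotes diffeomorphism.
We put $U=S^1\ttimes S^3$.
The letters $S$, $S'$, $S_i$ and so on stand for $S^2$-bundles over $S^2$, each of which is either trivial or the twisted bundle $S^2\ttimes S^2$.
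A connected $4$-manifold is \emph{even} if its universal cover is spin, and \emph{odd} otherwise.

\subsection{Surgery}

We use the following theorem of Gromov--Lawson and Schoen--Yau, and its equivariant version due to B\'erard-Bergery.

\begin{theo}[\cite{GL80,SY79,BB83}; see also \cite{Ha08}]\label{surgery}
The existence of a PSC metric on a closed manifold is preserved by surgeries of codimension at least three.
If a finite group acts, then the existence of an invariant PSC metric is preserved by equivariant surgeries of codimension at least three.
\end{theo}

Homotopic embedded circles in the interior of a $4$-manifold are isotopic.
This has two standard consequences, due to Wall; see \cite[Section~5.2]{GS99}.
The diffeomorphisms in them are the identity near the boundary.

\begin{itemize}
\item[(S1)] The two framings of a null-homotopic circle in $X$ give the surgered manifolds $X\#(S^2\times S^2)$ and $X\#(S^2\ttimes S^2)$.
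\item[(S2)] If $X$ is odd, these two manifolds are diffeomorphic.
Indeed, sweeping the circle over a sphere on which $w_2$ is non-zero exchanges the framings.
\end{itemize}

\subsection{Circle sums}\label{circle sums}

Let $X$ and $X'$ be closed $4$-manifolds, each with an embedded orientation-reversing circle.
Both circles have as tubular neighborhood the non-orientable disk bundle $\nu=S^1\ttimes D^3$.
Remove the interiors of these neighborhoods and glue the boundaries by a linear bundle isomorphism.
We call the result a \emph{circle sum} \cite{HKT94} and denote it by $X\circ X'$.
It may depend on the circles and on the isomorphism.

\begin{lem}\label{circle basic}
\begin{itemize}
\item[(i)] If $X$ and $X'$ admit PSC metrics, then so does every circle sum $X\circ X'$.
\item[(ii)] Let $M$ be closed and simply connected.
Every circle sum $X\circ(U\#M)$ along a generator of $\pi_1(U\#M)$ is diffeomorphic to $X\#M$.
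\end{itemize}
\end{lem}

\begin{proof}
Attaching $\nu\times[0,1]$ to $(X\sqcup X')\times[0,1]$ gives a cobordism to $X\circ X'$ consisting of a $1$-handle and a $2$-handle.
So (i) follows from Theorem~\ref{surgery}.
For (ii), note that $U$ is the double of $\nu$, and that a generating circle is isotopic to the core of one copy of $\nu$.
The complement of this copy in $U\#M$ is $\nu\#M$, and the linear gluing map extends over $\nu$.
\end{proof}

Let $\lambda$ be the non-trivial real line bundle over $\RP^2$.
We set
\[
\Lambda_{1}=P_{1}=\RP^2\times S^2,\qquad \Lambda_{-1}=\RP^4,
\]
and let $P_{-1}$ be the sphere bundle of $\lambda\oplus\lambda\oplus\R$.
Thus $P_{-1}$ is the double of the disk bundle of $\lambda\oplus\lambda$.
This disk bundle is the complement of a tubular neighborhood of $\RP^1$ in $\RP^4$, and hence
\begin{equation}\label{P double}
P_{-1}=\RP^4\circ\Lambda_{-1}.
\end{equation}

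\begin{lem}\label{order two}
Suppose that $\pi_1(X)$ contains an orientation-reversing element $\gamma$ of order two.
Then there are circle sums
\[
X\circ P_\ep\cong X\#S'_\ep\qquad(\ep=\pm1),
\]
where one of $S'_1,S'_{-1}$ is trivial and the other is twisted.
\end{lem}

\begin{proof}
The bundles $\R^3$ and $\lambda\oplus\lambda\oplus\R$ over $\RP^2$ are orientable and have different $w_2$.
Both are trivial over a M\"obius band in $\RP^2$, and the disk bundle over this band has boundary $U$.
Therefore $P_1$ and $P_{-1}$ are obtained from $U$ by surgery along the boundary $c$ of the band, with the two different framings.
Write $X\cong X\circ U$, using a circle representing $\gamma$ and a generating circle of $U$ disjoint from $c$.
In $X$ the circle $c$ represents $\gamma^{2}=1$, so (S1) applies.
\end{proof}

\subsection{Complex surfaces}\label{surfaces}

Our reference for this subsection is \cite[Chapters~3, 7 and~8]{GS99}; see also \cite{Mo77}.

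Let $F$ be the double cover of $\C\cup\{\infty\}$ branched at $0,1,\dots,2g+1$, and let $h$ be its covering involution.
For $1\leq i\leq 2g+1$, let $c_i\subset F$ be the preimage of the interval $[i-1,i]$, and let $t_i$ be the right-handed Dehn twist along $c_i$.
In the mapping class group, $h$ commutes with every $t_i$, and
\begin{equation}\label{relation}
t_1t_2\cdots t_{2g}\,t_{2g+1}^2\,t_{2g}\cdots t_2t_1=h.
\end{equation}
A genus $g$ Lefschetz fibration over $S^2$ whose monodromy factorization is the $2n$-th power of this word has total space diffeomorphic to $M(g,n)$.
For $g=1$ it is isomorphic to the elliptic fibration on $E(n)=M(1,n)$.

Every simply connected elliptic surface is diffeomorphic to some $E(n)_{p,q}$, with $n\geq1$ and $p,q\geq 1$ coprime, or to a blow-up of one.
Here $E(n)_{p,q}$ is obtained from $E(n)$ by logarithmic transformations along two regular fibers.
A transformation of multiplicity $p$ may be performed in $T^2\times D^2=S^1\times(S^1\times D^2)$ as the product of $S^1$ with $p$-framed surgery on the core of the solid torus.
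The complement of a regular fiber in $E(n)$ is simply connected and spin.
The surface $E(n)_{p,q}$ is spin exactly when $n$ is even and $pq$ is odd.

\section{Equivariant handles and quotients of doubles}\label{folding}

In this section $W$ is a compact oriented $4$-manifold with an orientation-preserving involution $\iota$.

\begin{defi}
The \emph{double} of $W$ is $DW=\del(W\times[-1,1])$, equipped with the involution $\tau(x,s)=(\iota x,-s)$.
If $\iota$ is free on $\del W$, then $\tau$ is free, and we set
\[
Q(W)=DW/\tau .
\]
\end{defi}

Equivalently, $Q(W)$ is $W$ with $x$ identified to $\iota x$ for every $x\in\del W$.
We regard $W=W\times\{1\}$ as a submanifold of $Q(W)$.

We attach $2$-handles to $W$ in two equivariant ways.
An \emph{invariant $2$-handle} is a copy of $D^2\times D^2$ on which $\iota$ acts orthogonally in each factor.
A \emph{free pair} consists of two disjoint $2$-handles exchanged by $\iota$.
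We call either of these an \emph{equivariant $2$-handle}.

\begin{lem}\label{fold}
Let $W'$ be obtained from $W$ by successively attaching equivariant $2$-handles.
Suppose that $\iota$ is free on $\del W$ and on $\del W'$.
\begin{itemize}
\item[(i)] If $Q(W)$ admits a PSC metric, then so does $Q(W')$.
\item[(ii)] If a single free pair is attached, then $Q(W')$ is obtained from $Q(W)$ by surgery along one circle, namely the image of the two attaching circles.
\item[(iii)] If a single invariant $2$-handle is attached, and $\iota=-1$ on it, then $Q(W')$ is a circle sum $Q(W)\circ\RP^4$.
\end{itemize}
\end{lem}

\begin{proof}
A $2$-handle $D^2\times D^2$ of $W'$ gives a $2$-handle $D^2\times(D^2\times[-1,1])$ of $W'\times[-1,1]$.
So $DW'$ is obtained from $DW$ by equivariant surgeries along circles, which replace $S^1\times D^3$ by $D^2\times S^2$.
Now (i) follows from Theorem~\ref{surgery}; note that the intermediate actions need not be free.
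In (ii), the two surgery regions are exchanged by $\tau$.
In (iii), $\tau$ acts by $-1$ on $S^1\times D^3$ and on $D^2\times S^2$.
The union of these is $S^4$ with the antipodal map, so $(D^2\times S^2)/\tau$ is the complement of a tubular neighborhood of $\RP^1$ in $\RP^4$.
\end{proof}

\begin{lem}\label{postpone}
In a sequence of equivariant $2$-handle attachments, any free pair can be moved to the end of the sequence without changing the equivariant diffeomorphism type.
\end{lem}

\begin{proof}
Let $e\cup\iota e$ be a free pair.
By general position, the attaching region of the next equivariant handle can be moved off the belt circle of $e$, and then off $e$, by an isotopy supported in a small neighborhood of $e$.
Perform the conjugate isotopy near $\iota e$ at the same time.
The two attachments then commute.
\end{proof}

We shall use two local models.
For $\ep=\pm1$, let $B=D^2\times D^2$ carry the involution $(x,z)\mapsto(\ep x,-z)$.
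If $\ep=1$, then $\del B$ contains the fixed circle $\del D^2\times\{0\}$.
By the \emph{cap} we mean the invariant $2$-handle, with action $(\id,-1)$, attached along this circle with the product framing.
If $\ep=-1$, the cap is empty.
Whenever the fixed set of $\del W$ and a neighborhood of it in $\del W$ are identified with those of $\del B$, we write $\widehat W$ for $W$ with the cap attached.
Then $\iota$ is free on $\del\widehat W$.
We have $\widehat B=S^2\times D^2$ for $\ep=1$ and $\widehat B=D^4$ for $\ep=-1$, so in both cases
\begin{equation}\label{local model}
Q(\widehat B)\cong\Lambda_\ep .
\end{equation}

\section{Equivariant handle decompositions of $M(g,n)$}\label{handles}

Fix $g,n\geq1$ and $\ep=\pm1$.
We put $h_1=\id_F$ and $h_{-1}=h$.

\subsection{The involution}

For $0\leq i\leq 2g$, let $F_i\subset F$ be the preimage of the rectangle $[-\frac12,i+\frac12]\times[-1,1]\subset\C$.
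Then $F_0$ is a disk, and $F_i$ is obtained from $F_{i-1}$ by attaching a band $[-1,1]\times[-1,1]$ along $\{\pm1\}\times[-1,1]$.
We choose the coordinates so that $h$ acts on this band by $-1$, and so that $c_i\subset F_i$ meets it in $[-1,1]\times\{0\}$.
The closure $\Delta$ of $F\setminus F_{2g}$ is an invariant disk.
We replace $c_{2g+1}$ by an isotopic curve in $F_{2g}$, which need not be invariant.

Consider the sequence of curves
\begin{equation}\label{word}
(c_1,\ c_1,c_2,\dots,c_{2g},\ c_{2g+1},\ c_{2g+1},c_{2g},\dots,c_2),\quad\text{repeated $n$ times}.
\end{equation}
By \eqref{relation} and a cyclic permutation, the product of the corresponding Dehn twists is $h^n$.
We call the first term of the whole sequence \emph{special}, the next $2g$ terms \emph{upper}, and the last $2g$ terms \emph{lower}.
The remaining
\[
k=(4g+2)n-4g-1
\]
terms are called \emph{spare}.

Let $\iota(x,z)=(h_\ep x,-z)$ on $F\times D^2$.
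Place the curves \eqref{word}, in order, in fibers $F\times\{e^{\sqrt{-1}\theta}\}$ with $0<\theta<\pi$.
Attach a $2$-handle along each of them with framing $-1$ relative to the fiber, together with its image under $\iota$.
Each term of \eqref{word} thus gives a free pair of Lefschetz handles.

The new boundary is an $F$-bundle over $S^1$, and $\iota$ covers the rotation by $\pi$.
The quotient bundle has monodromy $h_\ep h^n=h_{\ep'}$ up to isotopy, where $\ep'=(-1)^n\ep$.
It is therefore isomorphic to the quotient of the boundary of
\[
A=F\times D^2,\qquad \iota(x,z)=(h_{\ep'}x,-z).
\]
Lift such an isomorphism to the double covers and use it to glue in $A$.
We obtain a closed manifold $M$ with an orientation-preserving involution $\iota$.
It is a Lefschetz fibration over $S^2$ whose vanishing cycles are the sequence \eqref{word} taken twice.
Hence $M\cong M(g,n)$ by Subsection~\ref{surfaces}, and $A$ is a neighborhood of a regular fiber.

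\begin{lem}\label{QA}
The manifold $Q(A)$ admits a PSC metric.
\end{lem}

\begin{proof}
We have $DA=F\times S^2$, and $\tau$ is the product of $h_{\ep'}$ with the antipodal map.
Take the product of an $h$-invariant metric with a sufficiently small round metric.
\end{proof}

\subsection{The lower handles}

The complement $M\setminus\Int A$ is obtained from $F_{2g}\times D^2$ by attaching disjoint $2$-handles, namely the Lefschetz handles and $\Delta\times D^2$.
Any of these can instead be regarded as attached to $A$ along its belt circle.
We set
\[
N=A\cup(\text{lower pairs})\cup(\Delta\times D^2).
\]
Thus $N$ is obtained from $A$ by attaching $2g$ free pairs and one invariant $2$-handle.

The following observation will be used several times.
The framing of a Lefschetz handle differs by one from the fiber framing.
So a copy of its vanishing cycle in an adjacent fiber is a longitude of the solid torus that the handle adds to the boundary.
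In particular, \emph{this copy is isotopic to the belt circle of the handle}.

\begin{lem}\label{N simply connected}
The space $N\setminus\Int A$ is simply connected.
\end{lem}

\begin{proof}
Its fundamental group is the quotient of $\pi_1(\del A)=\pi_1(F)\times\Z$ by the belt circles.
The belt circles of the lower handles are vanishing cycles in consecutive fibers of $\del A$.
Passing one of these handles changes the identification of the fibers by the Dehn twist along its vanishing cycle, and this twist acts trivially once that cycle is killed.
So these belt circles kill the normal closure of $c_2,\dots,c_{2g+1}$ in $\pi_1(F)$.
This is all of $\pi_1(F)$, because these curves form a chain whose complement is a disk.
Finally, the belt circle of $\Delta\times D^2$ is a section of $\del A\to S^1$, and it kills the remaining $\Z$.
\end{proof}

\subsection{The upper handles}

Let $B=F_0\times D^2$, which is the local model of Section~\ref{folding}.
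For $0\le i\le 2g$, let $V_i$ be the union of $F_i\times D^2$ with the first $i$ upper pairs, so that $V_0=B$.
The next lemma is the key step.

\begin{lem}\label{trade}
For $1\leq i\leq 2g$, the manifold $V_i$ is obtained from $V_{i-1}$ by attaching one invariant $2$-handle.
This holds for any framings of the upper pairs.
\end{lem}

\begin{proof}
We have $V_i=V_{i-1}\cup G\cup e\cup\iota e$.
Here $G$ is the product of the $i$-th band with $D^2$, which is a $1$-handle, and $e$ is a $2$-handle attached along $c_i\times\{z\}$ for some $z\in S^1$.
The attaching circles of $e$ and $\iota e$ each run over $G$ once, parallel to its core.
They pass through the points $(0,z)$ and $(0,-z)$ of the boundary of the cocore $[-1,1]\times D^2$.

Use the line through $(0,\pm z)$ as one coordinate axis of the cocore.
We can then write
\[
G=[-1,1]\times[-1,1]\times D^2,\qquad \iota(u,v,y)=(\ep u,-v,\sigma y)
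\]
with $\sigma\in O(2)$, in such a way that $G$ is attached to $V_{i-1}$ along $\{u=\pm1\}$, meets $e$ in $\{v=1\}$, and meets $\iota e$ in $\{v=-1\}$.

The face $\{v=1\}$ is the part of the attaching region of $e$ lying over an arc of the attaching circle.
Any change of the normal framing over an arc extends over the core of $e$.
So we may write $e=D_+\times D^2$, where $D_+$ is a half-disk with diameter $[-1,1]\times\{1\}$, compatibly with the product structure of $G$.
Parametrize $\iota e=D_-\times D^2$ by symmetry.
Then
\[
G\cup e\cup\iota e=D\times D^2,\qquad D=D_-\cup[-1,1]^2\cup D_+ .
\]
The set $D$ is a disk, $\iota$ acts linearly on both factors, and $D\times D^2$ meets $V_{i-1}$ exactly in $\del D\times D^2$.
\end{proof}

Write $B\cong[-3,3]\times D^3$ with $\iota(t,y)=(-t,\rho y)$, where $\rho=-1$ if $\ep=-1$, and $\rho$ is a reflection if $\ep=1$.
Put
\[
B'=[1,3]\times D^3,\qquad H=[-1,1]\times D^3,
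\]
so that $B=B'\cup H\cup\iota B'$.

\begin{lem}\label{special}
The attaching circles of the special pair are equivariantly isotopic in $\del V_1$ to circles in $\del B\cap B'$ and $\del B\cap\iota B'$ which are disjoint from the invariant $2$-handle of $V_1$.
\end{lem}

\begin{proof}
We use the notation of the previous proof with $i=1$.
The special curve is a copy of $c_1$ in a fiber adjacent to that of $e$.
It is therefore isotopic to the belt circle $\{x\}\times\del D^2$ of $e$, where $x\in\Int D_+$.
Move $x$ within $D_+$ to $\del D$, and then push the circle off the handle.
The result is a small meridian of the attaching circle $\del D\times\{0\}\subset\del B$.
This isotopy takes place near $e$ and the annulus between the two copies of $c_1$.
That region is disjoint from its image under $\iota$, so the isotopy extends equivariantly.

The meridian lies in a $3$-ball in $\del B$ which is disjoint from its image.
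Since the complement of the fixed set in $\del B$ is connected, we can choose the coordinates on $B$ so that this ball lies in $B'$.
\end{proof}

From now on we regard the special pair as attached in this position, before the invariant handles of Lemma~\ref{trade}.
Let $Z$ be the union of $B'$ with the special handle attached to it.
Then $Z$ and $\iota Z$ are disjoint.
We define
\[
C=M\setminus\Int(Z\cup\iota Z),\qquad W=M\setminus\Int(Z\cup H\cup\iota Z).
\]
Reading the decomposition of $M$ from the side of $A$, we obtain the following.

\begin{prop}\label{decomposition}
The manifold $W$ is obtained from $N$ by attaching $k$ free pairs and then $2g$ invariant $2$-handles.
The manifold $M\setminus\Int B$ is obtained from $W$ by attaching one more free pair.
\end{prop}

\begin{proof}
By Lemmas~\ref{trade} and~\ref{special}, $M\setminus\Int N$ is built from $B$ by attaching the special pair, then $2g$ invariant $2$-handles, and then the $k$ spare pairs.
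Turn these handles upside down.
\end{proof}

\section{Logarithmic transformations}\label{logs}

In this section $g=1$, so that $M=E(n)$.
For a manifold containing $A$, the subscript $p,q$ denotes the result of logarithmic transformations along two fibers in $\Int A$.
These are not required to respect $\iota$.
We need a relative form of the stabilization theorems of Moishezon \cite{Mo77} and Gompf \cite{Go91}.
We prove it by the round handle argument of Baykur--Sunukjian \cite{BS13}.

\begin{lem}\label{log}
Let $p,q$ be coprime.
Let $m\geq1$ if $n$ is odd, and $m\geq2$ if $n$ is even.
For any $S_1,\dots,S_m$, there are $S_1',\dots,S'_m$ and a diffeomorphism
\[
N_{p,q}\#S_1\#\cdots\#S_m\cong N\#S'_1\#\cdots\#S'_m
\]
which is the identity on the boundary.
\end{lem}

\begin{proof}
We may assume that $p$ is odd.
Let $N_0=N$, let $N_1$ be the result of the transformation of multiplicity $p$, and let $N_2=N_{p,q}$.
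By Lemma~\ref{N simply connected} and van Kampen's theorem, each $N_i$ is simply connected.
Moreover, the complement in $N_{i-1}$ of the $i$-th torus has trivial fundamental group for $i=1$, and fundamental group $\Z/p$ for $i=2$.
The unique spin structure on $N\setminus\Int A$ is the restriction of that on $E(n)\setminus\Int A$.
So $N_i$ is spin exactly when the corresponding elliptic surface is spin.

The $i$-th transformation is the product of $S^1$ with an integral surgery.
Its trace is therefore $N_{i-1}\times[0,1]$ with a round handle $S^1\times D^2\times D^2$ attached, that is, with one $2$-handle and one $3$-handle.
The level between these two handles is obtained from each of $N_{i-1}$ and $N_i$ by surgery along a circle.
By (S1),
\begin{equation}\label{step}
N_i\#S\cong N_{i-1}\#S'
\end{equation}
relative to the boundary, for some bundles $S,S'$ depending on $i$.
We consider three cases.

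Suppose that $n$ is odd.
Then all $N_i$ are odd, and the lemma follows from \eqref{step} and (S2).

Suppose that $n$ is even and $N_2\#S_1\#\cdots\#S_m$ is odd.
By (S2) we may assume that $S_1$ is twisted.
Then all $N_i\#S_1$ are odd, and \eqref{step} and (S2) give $N_2\#S_1\#S_2\cong N_0\#S_1\#S_2$.

Suppose finally that $N_2\#S_1\#\cdots\#S_m$ is spin.
Then all $S_j$ are trivial, $n$ is even and $pq$ is odd, so all $N_i$ are spin.
The complement of the $i$-th torus has a unique spin structure, and this extends over both $N_{i-1}$ and $N_i$.
The only obstruction to extending the spin structure of $N_{i-1}$ over the trace is evaluated on the disk $\{\mathrm{pt}\}\times D^2\times\{0\}$.
It vanishes, since a parallel copy of this disk lies in $N_i$.
So the middle level is spin, and both bundles in \eqref{step} are trivial.
Applying \eqref{step} twice finishes the proof.
\end{proof}

\section{The proofs of Theorems~\ref{main} and~\ref{diffeo}}\label{proofs}

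We first combine the previous three sections into a statement which does not involve $X$.

\begin{prop}\label{Y}
Let $M'$ be $M(g,n)$ or $E(n)_{p,q}$, and let $\ep=\pm1$.
There are a closed connected $4$-manifold $Y_\ep$ with $\pi_1(Y_\ep)\cong\Z$ and a bundle $S_\ep$ with the following properties.
\begin{itemize}
\item[(i)] $Y_\ep\#S_\ep\cong U\#M'$.
\item[(ii)] Some circle sum $\Lambda_\ep\circ Y_\ep$ along a generator of $\pi_1(Y_\ep)$ admits a PSC metric.
\end{itemize}
\end{prop}

\begin{proof}
We use the notation of Section~\ref{handles}, and first treat $M'=M$.
The involution exchanges the two boundary components of $C$, so we can set $Y_\ep=Q(C)$.

The space $C\setminus\Int A$ is obtained from $N\setminus\Int A$ by attaching $2$-handles and the $3$-handle $H$.
By Lemma~\ref{N simply connected} it is simply connected, and hence so is $C$.
Thus $\pi_1(Y_\ep)\cong\Z$, and the arc $[-1,1]\times\{0\}\subset H$ closes up to a generating circle.

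We prove (i).
The manifold $C'=M\setminus\Int(B'\cup\iota B')$ is obtained from $C$ by attaching one free pair.
To form $Q(C')$, we remove two balls from $M$ and identify their boundaries by the restriction of an orientation-preserving diffeomorphism between the balls.
So $Q(C')\cong U\#M$.
By Lemma~\ref{fold}(ii), $Q(C')$ is obtained from $Y_\ep$ by surgery along a circle, which can be pushed into the simply connected region $\Int C\setminus A$.
Now (S1) gives (i), by a diffeomorphism which is the identity on $A$.

Next we show that
\begin{equation}\label{QW}
Q(\widehat W)\cong\Lambda_\ep\circ Y_\ep .
\end{equation}
The part of $DC$ lying over $H$ is $\del([-1,1]^2)\times D^3=S^1\times D^3$, on which $\tau$ acts freely by $(-1,\rho)$.
Its quotient is a tubular neighborhood of the generating circle.
The double $DW$ is obtained from $DC$ by replacing this part with $[-1,1]^2\times\del D^3=D^2\times S^2$.
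The union of these two pieces is $DH$.
If $\ep=1$, attaching the cap to $W$ or to $H$ has the same effect on $D^2\times S^2$, namely surgery along its fixed circle with the product framing.
Therefore, equivariantly,
\[
D\widehat W=\bigl(DC\setminus\Int(S^1\times D^3)\bigr)\cup\bigl(D\widehat H\setminus\Int(S^1\times D^3)\bigr).
\]
Since $\widehat H\cong\widehat B$, taking quotients and using \eqref{local model} gives \eqref{QW}.

By Proposition~\ref{decomposition}, $\widehat W$ is obtained from $A$ by attaching equivariant $2$-handles.
So $Q(\widehat W)$ admits a PSC metric by Lemmas~\ref{QA} and~\ref{fold}(i).
This proves (ii) for $M'=M$.

Now let $M'=E(n)_{p,q}$, so that $g=1$ and $k=6n-5$.
We set $Y_\ep=Q(C)_{p,q}$.
The proofs of (i) and \eqref{QW} took place outside $A$.
Hence (i) still holds, so that $\pi_1(Y_\ep)\cong\Z$ with the same generator, and $Q(\widehat W)_{p,q}\cong\Lambda_\ep\circ Y_\ep$.

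By Lemma~\ref{postpone}, $\widehat W$ is obtained by attaching the $k$ spare pairs to a manifold $W_0$, which is itself obtained from $N$ by attaching invariant $2$-handles.
Free pairs do not change the fixed set of the boundary, so $\iota$ is free on $\del W_0$.
As before, $Q(W_0)$ admits a PSC metric.
The space $W_0\setminus\Int A$ is simply connected, and remains so as the spare pairs are attached.
So Lemma~\ref{fold}(ii) and (S1) give
\[
Q(\widehat W)_{p,q}\cong Q(W_0)_{p,q}\#S_1\#\cdots\#S_k .
\]
We have $k\geq1$, and $k\geq 7$ when $n$ is even.
Apply Lemma~\ref{log} to $N\subset Q(W_0)$.
The right-hand side becomes $Q(W_0)\#S_1'\#\cdots\#S'_k$, which admits a PSC metric by Theorem~\ref{surgery}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A sum with a simply connected manifold preserves the hypothesis on $\pi_1(X)$, and a blow-up preserves the existence of a PSC metric.
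By induction, it suffices to treat $X\#M'$ with $M'$ as in Proposition~\ref{Y}.

Let $S'_{\pm1}$ be the bundles of Lemma~\ref{order two}.
We claim that
\begin{equation}\label{match}
Y_\ep\#S'_\ep\cong U\#M'
\end{equation}
for at least one $\ep$.
If some $Y_\ep$ is odd, this follows from Proposition~\ref{Y}(i) and (S2).
If both are even, then each $S_\ep$ is trivial exactly when $M'$ is spin, so $S_1=S_{-1}$.
Since $S'_1\neq S'_{-1}$, we have $S'_\ep=S_\ep$ for one value of $\ep$.
This proves the claim, and we fix such an $\ep$.

There is a circle sum $P_\ep\circ Y_\ep$, along a generator of $\pi_1(Y_\ep)$, which admits a PSC metric.
For $\ep=1$ this is Proposition~\ref{Y}(ii).
For $\ep=-1$ we use \eqref{P double} to write it as $\RP^4\circ(\Lambda_{-1}\circ Y_{-1})$, with disjoint circles in $\Lambda_{-1}$, and apply Lemma~\ref{circle basic}(i) as well.

By general position, the circle in $P_\ep$ used here is disjoint from the one used in Lemma~\ref{order two}.
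Then $X\circ P_\ep\circ Y_\ep$ admits a PSC metric by Lemma~\ref{circle basic}(i).
On the other hand,
\begin{align*}
X\circ P_\ep\circ Y_\ep
&\cong(X\#S'_\ep)\circ Y_\ep
\cong X\circ(Y_\ep\#S'_\ep)\\
&\cong X\circ(U\#M')
\cong X\#M' .
\end{align*}
The first diffeomorphism is Lemma~\ref{order two}.
The second holds because a circle in $X\#S'_\ep$ can be isotoped off the simply connected summand.
The last two are \eqref{match} and Lemma~\ref{circle basic}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diffeo}]
Take $g=1$ and $\ep=-1$ in Section~\ref{handles}.
Since $n$ is even, we have $\ep'=-1$, and $\iota$ has exactly eight fixed points.
The quotient $(\del B\times[-1,1])/\tau$ is $\RP^4$ with an open ball removed.
Therefore
\[
Q(M\setminus\Int B)_{p,q}\cong\RP^4\#E(n)_{p,q}.
\]

Identify $F$ with $\R^2/\Z^2$ so that $h=-1$.
The belt circles of the two consecutive lower handles are isotopic to curves in nearby fibers of $\del A$, and the classes of these curves form a basis of $H_1(F)$.
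After a linear change of coordinates on $F$ and an equivariant isotopy, they are $c_1$ and $c_2$.
So Lemma~\ref{trade} applies also to $A$ with the lower pairs attached.
It shows that this manifold consists of a $4$-ball, two invariant $2$-handles, and the invariant $2$-handle $\Delta\times D^2\subset A$.
Hence $N$ is a $4$-ball with four invariant $2$-handles.

By Proposition~\ref{decomposition} and Lemma~\ref{postpone}, $M\setminus\Int B$ is obtained by attaching $k+1=6n-4$ free pairs to a manifold $W_0\supset N$, which is a $4$-ball with six invariant $2$-handles.
All fixed points are isolated, so $\iota=-1$ on the ball and on each of these six handles.
By \eqref{local model} and Lemma~\ref{fold}(iii), $R_n=Q(W_0)$ is an iterated circle sum of seven copies of $\RP^4$.
As in the proof of Proposition~\ref{Y}, Lemma~\ref{fold}(ii), (S1) and Lemma~\ref{log} give
\[
\RP^4\#E(n)_{p,q}\cong R_n\#S'_1\#\cdots\#S'_{6n-4}.
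\]
The left-hand side is even, so every $S'_j$ is trivial.
\end{proof}

\begin{rem}
The seven summands of $R_2$ all have the same sign, in the following sense.
One has $\Omega_4^{\mathrm{Pin}^+}\cong\Z/16$, where the two $\mathrm{Pin}^+$ structures on $\RP^4$ represent $\pm1$ and $K3$ represents $8$ \cite{KT90}.
A $\mathrm{Pin}^+$ structure on $R_2$ induces one on each summand, and the bordism class of $R_2$ is the sum of the seven resulting signs.
This sum is $8\pm1\equiv\mp7$ modulo $16$, which forces the signs to agree.
\end{rem}

\section{An obstruction when $w_1$ has an integral lift}\label{obstruction}

The following proposition is a version of the obstruction of Ruberman--Saveliev \cite{RS07}, who treat $X=S^1\ttimes S^3$ in their Example~6.4.
We include a proof in the generality that we need.

\begin{prop}\label{RS}
Let $X$ be a closed connected $4$-manifold which admits a PSC metric.
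Suppose that $w_2(X)=0$ and that $w_1(X)$ lifts to $H^1(X;\Z)$.
Then $X\#K3$ admits no PSC metric.
\end{prop}

\begin{proof}
If $w_1(X)=0$, then $X$ is spin with $\hat A(X)=0$, and the theorem of Lichnerowicz applies to $X\#K3$.
Otherwise $w_1(X)$ lifts to a primitive class.
The corresponding infinite cyclic cover $X_\infty$ is orientable, and a $\mathrm{Pin}^+$ structure on $X$ induces a spin structure on it.
The generating deck transformation $T$ reverses the orientation and preserves the lifted $\mathrm{Pin}^+$ structure.

Suppose that $X\#K3$ has a PSC metric.
Its infinite cyclic cover is $X_\infty$ with summands indexed by $j\in\Z$, which are alternately $K3$ and $\overline{K3}$.
Let $X_i$ be obtained from $X_\infty$ by adding only the summands with $j\geq i$.
One end of $X_i$ covers $X$ and the other covers $X\#K3$.
Choose a metric on $X_i$ which agrees with the lifted PSC metrics outside a compact set.

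By \cite[Sections~3 and~4]{GL83}, the chiral Dirac operator of $X_i$ is Fredholm, and its index $\ind X_i$ does not depend on the metric over the compact set.
The relative index theorem there gives
\[
\ind X_0-\ind X_1=\pm\hat A(K3)=\pm2 .
\]
The map $T$ induces an orientation-reversing diffeomorphism $X_0\to X_1$ which is an isometry outside a compact set, so $\ind X_1=-\ind X_0$.
Thus $\ind X_0=\pm1$.
This is impossible, since the Dirac operator in dimension four is quaternion-linear and so has even complex index.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dichotomy}]
If there is an orientation-reversing element of order two, apply Theorem~\ref{main}.
Suppose that there is none.
No finite cyclic factor of $\pi_1(X)$ has order divisible by four, so $w_1$ vanishes on all of these factors.
Hence $w_1$ lifts to $H^1(X;\Z)$, and Proposition~\ref{RS} applies.
\end{proof}

\section{Examples}\label{examples}

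\begin{ex}
The covering involution of Kreck's manifold is a free involution of $22(S^2\times S^2)$.
By \cite{Kr84}, it is topologically but not smoothly conjugate to the covering involution of $\RP^4\#11(S^2\times S^2)$.
Theorem~\ref{main} shows that it preserves a PSC metric.
\end{ex}

\begin{ex}
Let $\Sigma$ be a closed connected surface.
The product $\RP^2\times\Sigma$ admits a PSC metric, obtained by making the first factor small and round.
Hence $(\RP^2\times\Sigma)\#K3$ admits one.
So do $\RP^4\#M(g,n)$ and $(\RP^2\times\Sigma)\#M(g,n)$ for all $g$ and $n$.
Here $c_1^2(M(g,n))=4(g-1)(n-2)$ can be arbitrarily large.
\end{ex}

\begin{ex}
The surfaces $E(2)_{p,q}$ with $p,q$ odd and coprime are homeomorphic to $K3$, and they realize infinitely many smooth structures \cite[Section~3.3]{GS99}.
Baykur \cite{Ba26} discusses summing such a family with a fixed non-orientable manifold as a possible source of exotic structures, and notes that the Seiberg--Witten invariants of the orientation covers vanish.
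For this family and the summand $\RP^4$, Theorem~\ref{diffeo} shows that the sums are in fact all diffeomorphic:
\[
\RP^4\#E(2)_{p,q}\cong R_2\#8(S^2\times S^2)\cong\RP^4\#K3 .
\]
\end{ex}

\end{document}
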